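\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\title[The mCH equation after wave breaking]
{Soliton resolution after wave breaking for entropy solutions of the modified Camassa-Holm equation with a nonzero background}
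\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Classical solutions of the modified Camassa-Holm (mCH) equation with a nonzero background can break in finite time. Shocks in $u_x$ then dissipate energy, and the flow ceases to be isospectral. We prove that every initial value $u_0\in 1+H^1(\R)$ whose momentum has a finite negative part, in particular every $u_0\in1+H^2(\R)$, generates a unique global entropy solution, and that this solution resolves into solitons as $t\to\infty$. No sign, smallness, weighted decay or spectral condition is imposed. The speeds of the solitons lie in $(3,9]$ and are given by the limits of the time-dependent eigenvalues of the Lax operator. The proof rests on a gauge in which the Lax pair makes sense across shocks and has curvature bounded by the energy dissipation measure. We deduce that all long-time limits of the solution have nonnegative momentum, are reflectionless, and have at most one positive eigenvalue.
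\end{abstract}

\maketitle

\noindent{\sl Keywords\/}: Modified Camassa-Holm equation; wave breaking; entropy solution; soliton resolution; reflectionless potential.

\vskip 0.2cm
\noindent{\bf AMS Subject Classification 2020:} 35B40; 35L65; 35Q51; 37K15; 37K40.

\tableofcontents

\section{Introduction}

This paper determines the long-time behavior of solutions of the modified Camassa-Holm (mCH) equation
\begin{equation}\label{mch}
m_t+\big((u^2-u_x^2)m\big)_x=0,\qquad m=u-u_{xx},\qquad (t,x)\in\R^+\times\R,
\end{equation}
with $u\to1$ as $|x|\to\infty$, whether or not they break. Any other nonzero constant background reduces to this one by scaling. The equation was derived by Fuchssteiner \cite{Fu} and by Olver and Rosenau \cite{OR} as a cubic relative of the Camassa-Holm (CH) equation \cite{CH}. It is the compatibility condition of the Lax pair \cite{Qiao}
\begin{equation}\label{lax}
\Phi_x=U\Phi,\qquad \Phi_t=\big(V-(u^2-u_x^2)U\big)\Phi,
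\end{equation}
where
\[
U=\frac12\begin{pmatrix}-1&\lambda m\\-\lambda m&1\end{pmatrix},\qquad
V=\begin{pmatrix}\lambda^{-2}&-\lambda^{-1}(u-u_x)\\ \lambda^{-1}(u+u_x)&-\lambda^{-2}\end{pmatrix}.
\]
Its solitons \cite{Ma,BKS1} are $u=1+Q_\lambda(x-c(\lambda)t)$, where $\frac12\le\lambda<1$, $c(\lambda)=1+2\lambda^{-2}$, and
\begin{equation}\label{soliton}
Q_\lambda(x)=\frac{1-\rho_\lambda(y)^2}{2\lambda^2},\qquad x=\int_0^y\rho_\lambda,\qquad
\rho_\lambda(y)=1-\frac{2(1-\lambda^2)}{1+\lambda\cosh(\sqrt{1-\lambda^2}\,y)}.
\end{equation}
The profile $Q_\lambda$ is even and strictly decreasing on $\R^+$, and $|Q_\lambda'|\le Q_\lambda\le Q_\lambda(0)=2/\lambda-2$. It is smooth for $\lambda>\frac12$, while the highest wave $Q_{1/2}$ is $C^1$ but not $C^2$.

Boutet de Monvel, Karpenko and Shepelsky developed a Riemann-Hilbert (RH) approach to \eqref{mch} for positive momentum \cite{BKS1} and found the long-time asymptotics in the absence of solitons \cite{BKS2}. Yang, Tian and Li \cite{YTL} included finitely many solitons, for data in weighted spaces satisfying spectral assumptions. Orbital stability of smooth solitons and multi-solitons is studied in \cite{DLL,LTT}. For other equations, recent results include the asymptotic stability of smooth CH multi-solitons \cite{CLLW}, soliton resolution for the Benjamin-Ono equation \cite{GGM}, and the long-time asymptotics of integrable reflectionless solutions of KdV \cite{Eck}. In all these works the flow is isospectral.

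The global Cauchy problem for \eqref{mch} on a nonzero background was taken up by Yang, Fan and Liu \cite{YFL}. Their main theorem asserts that classical solutions are global when $m_0>0$ and $m_0-1\in H^{2,1}(\R)\cap H^{1,2}(\R)$. This needs a further hypothesis, because the breaking mechanism known on the zero background \cite{GLOQ,GL2} also operates in that class; see Remark \ref{rembreak}. A theory for general data must therefore use weak solutions. On the zero background, Gao and Liu \cite{GL1,GL2} constructed global weak solutions and showed that they are not unique, and Zhang \cite{Zh} proved existence and uniqueness under an entropy condition. We know of no earlier description of the long-time behavior of weak solutions of \eqref{mch} with general data.

Our aim is to give such a description on a nonzero background. Three obstacles separate this problem from the isospectral one.
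\begin{itemize}
\item[1)] At a shock, $m$ has an atom exactly where $u^2-u_x^2$ jumps, so \eqref{lax} has no meaning, and the scattering data are not conserved. We remove $m$ from the Lax pair by a gauge transformation. The zero-curvature equation then becomes an entropy balance, and its defect is bounded by the energy dissipation measure, which has finite mass on $\R^+\times\R$.
\item[2)] If $m$ changes sign, the spectral problem is not self-adjoint. We prove a Liouville theorem: a solution which exists without dissipation for all $t\in\R$ has $m\ge0$. On bounded sets of $\lambda$, the spectral problem therefore behaves like a self-adjoint one at large times.
\item[3)] There is no RH problem with explicit time dependence, and the reflection coefficient has no regularity, so the steepest descent method does not apply. We show instead that every long-time limit is reflectionless, using only that the reflection coefficient converges in measure.
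\end{itemize}

To state the result, put $v=u_x$ and $K(x)=\frac12e^{-|x|}$, and write the Cauchy problem for \eqref{mch} as
\begin{equation}\label{weak}
u_t+\big(\tfrac13u^3+P\big)_x=0,\qquad P=K*\big(\tfrac23u^3+uv^2\big)+K_x*\big(\tfrac13v^3\big),\qquad u(0)=u_0.
\end{equation}
For a smooth solution, differentiation gives
\[
v_t+(u^2-v^2)v_x=S,\qquad S:=\tfrac23u^3-uv^2-P .
\]
This is a scalar balance law for $v$ with cubic flux, and we impose the usual entropy condition on it. The phase space is
\[
\cX=\big\{u\in1+H^1(\R):\ m=u-u_{xx}\text{ is a Radon measure with } m^-(\R)<\infty\big\},
\]
where $m^-$ is the negative part of $m$. It contains every $u\in1+H^1(\R)$ with $m\ge0$. It also contains $1+H^2(\R)$, because $m^-\le(m-1)^2$.

\begin{definition}
An \emph{entropy solution} is a distributional solution $u\in1+C([0,\infty);H^1(\R))$ of \eqref{weak} with values in $\cX$, such that $m^-(t)(\R)$ is locally bounded in $t$ and
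\begin{equation}\label{entropy}
\mu_\eta:=\eta'(v)S+2uv\,\eta(v)-\eta(v)_t-\big(u^2\eta(v)-\zeta(v)\big)_x\ \ge0
\end{equation}
for every convex $\eta\in C^2(\R)$, where $\zeta'(\xi)=\xi^2\eta'(\xi)$.
\end{definition}

Let $\lambda_1(t)<\lambda_2(t)<\cdots$ be the eigenvalues in $(0,1)$ of the spatial Lax equation at time $t$; see Sections \ref{subgauge} and \ref{secdirect}. We put $\lambda_j(t)=1$ if there are fewer than $j$ of them. Our main result is the following.

\begin{theorem}\label{main}
For every $u_0\in\cX$ the Cauchy problem \eqref{weak} has a unique global entropy solution $u$. The limits $\lambda_j^\infty=\lim_{t\to\infty}\lambda_j(t)$ exist, lie in $[\frac12,1]$, and tend to $1$ as $j\to\infty$. Let $N\in\{0,1,\dots,\infty\}$ be the number of indices with $\lambda_j^\infty<1$. For these indices there are positions $x_j(t)$ with
\[
\frac{x_j(t)}{t}\to c(\lambda_j^\infty)\in(3,9],\qquad |x_i(t)-x_j(t)|\to\infty\quad(i\ne j)
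\]
as $t\to\infty$, such that
\begin{equation}\label{resolution}
\lim_{k\to N}\ \limsup_{t\to\infty}\Big\|u(t)-1-\sum_{j=1}^kQ_{\lambda_j^\infty}\big(\cdot-x_j(t)\big)\Big\|_{W^{1,p}(\R)}=0,\qquad 2<p<\infty .
\end{equation}
If $m_0\ge0$, this also holds for $p=\infty$. When $N$ is finite, the outer limit means $k=N$.
\end{theorem}

In particular $\inf_xu(t,x)\to1$ and $\sup_xu(t,x)\to2/\lambda_1^\infty-1\le3$, however large the initial wave is.

\begin{remark}\label{rembreak}
A classical solution agrees with the entropy solution as long as it exists, but it need not be global. Along $\dot x=u^2-v^2$ one has $\frac{d}{dt}m^{-1}=2v$ and $\dot v=S$. For $m_0>0$, Lemma \ref{lemexist} gives $|S|\le C$ with $C$ depending only on $\|u_0-1\|_{H^1}$. Hence
\[
0<m^{-1}\le m_0(x_0)^{-1}+2u_0'(x_0)t+Ct^2
\]
on the curve issued from $x_0$, and the solution breaks if $u_0'(x_0)<0$ and $m_0(x_0)u_0'(x_0)^2>C$. This is the argument of \cite{GLOQ,GL2}. The condition is met after adding a tall smooth bump of small mass to any nonconstant positive $m_0\in1+C_c^\infty(\R)$, at a point where $u_0'<0$.
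\end{remark}

\begin{remark}
The final solitons are not in general those of the initial spectrum. If $m_0$ is $1$ plus a sufficiently narrow bump of mass greater than $2\pi$, then $\lambda_1(0)<\frac12\le\lambda_1^\infty$. For $m_0\ge0$, Lemma \ref{lemeig} bounds the total motion of each eigenvalue by the dissipated energy. The theorem gives no rate of convergence, and it does not decide whether the shocks disappear in finite time.
\end{remark}

The existence and uniqueness statement follows the method of Kruzhkov \cite{Kr}, as does \cite{Zh}; the new content of Theorem \ref{main} is the asymptotic description. Its proof uses several known ideas. Classifying long-time limits by rigidity theorems goes back to Martel and Merle \cite{MM}. That limit points should be reflectionless is suggested by Remling's theorem on spatial shifts \cite{Re}. Proposition \ref{prosum} is a local sum rule in the spirit of Deift and Killip \cite{DK}, and the normalization \eqref{normal} is the WKB correction used in \cite{CK}. The evolution equations for scattering data are those of soliton perturbation theory \cite{KN}.

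In Section \ref{secexist} we construct the entropy solution and compute the curvature of its Lax pair. Section \ref{seclimit} contains the Liouville theorem. The discrete spectrum is studied in Section \ref{secdirect} and the continuous spectrum in Section \ref{seccont}. In Section \ref{secres} we identify the limits and prove Theorem \ref{main}.

\vskip 0.1cm
\noindent{\bf Notations.} We write $\omega=u^2-v^2$, $p=u+v$, $q=u-v$, $\cE(t)=\frac12\|u(t)-1\|_{H^1}^2$, and
\[
J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad \sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad \Sigma=(-\infty,-1]\cup[1,\infty).
\]
For $f,g\in\CC^2$, $\det(f,g)$ is the determinant with columns $f,g$, and we put $f\cdot g=f^Tg$ and $[f]=\im(\bar f_1f_2)$. We often use that $\det(Af,g)=-\det(f,Ag)$ for a traceless matrix $A$. The total mass of a measure is denoted by $\|\cdot\|$. Constants $C$, and those implied by $\lesssim$ and $\asymp$, may depend on $u_0$ and on the compact set of $\lambda$ under consideration. The symbol $C_\lambda$ stands for a bound of the form $C(\im\lambda)^{-C}$.

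\section{Existence of global solutions}\label{secexist}

\subsection{Entropy solutions}

For $u\in\cX$ and almost every $x$,
\begin{equation}\label{pq}
q(x)=\int_{-\infty}^xe^{x'-x}\,dm(x'),\qquad p(x)=\int_x^\infty e^{x-x'}\,dm(x').
\end{equation}
Hence $|v|\le u+\|m^-\|$. Since $|m|=m+2m^-$ and $v_x=u-m$, bounds for $\|u-1\|_{H^1}$ and $\|m^-\|$ give a constant $M\ge1$ with
\begin{equation}\label{bounds}
\|u-1\|_{H^1}+\|m^-\|+\|u\|_{L^\infty}+\|v\|_{L^\infty}+\sup_x|v_x|([x,x+1])\le M .
\end{equation}
Then $P-\frac23$ is bounded in $L^2\cap W^{1,\infty}$. We fix $\ell=\ell(M)$ so large that \eqref{bounds} implies
\begin{equation}\label{ell}
\int_x^{x+\ell}u\ge2M+1,\quad\text{and therefore}\quad m([x,x+\ell])\ge1,\qquad x\in\R .
\end{equation}

\begin{lemma}\label{lemexist}
For $u_0\in\cX$ there is exactly one entropy solution. It satisfies $\|m^-(t)\|\le\|m_0^-\|$, and \eqref{bounds} holds with $M$ depending only on $\cE(0)$ and $\|m_0^-\|$. The measure $\nu=\mu_{\xi^2/2}$ has the form $\nu(t)\,dt$, and
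\begin{equation}\label{diss}
\int_s^t\|\nu(\tau)\|\,d\tau=\cE(s)-\cE(t),\qquad |\mu_\eta|\le\|\eta''\|_{L^\infty(-M,M)}\,\nu\quad\text{for all real }\eta\in C^2 .
\end{equation}
\end{lemma}

\begin{proof}
Equation \eqref{weak} and the definition of $\nu$ give
\begin{equation}\label{energy}
\tfrac12\big((u-1)^2+v^2\big)_t+\Big(\tfrac12u^2v^2-\tfrac14v^4+(u-1)(P-\tfrac23)+\int_1^u\big(\tfrac13s^3-s^2+\tfrac23\big)ds\Big)_x=-\nu .
\end{equation}
Under \eqref{bounds} the flux is bounded in $L^1(\R)$.

\emph{Existence.} Add $\varepsilon u_{xx}$ to the right side of \eqref{weak} and mollify $u_0$. Since
\[
\|\tfrac13u^3+P-1\|_{H^k}\le C(k,\|u\|_{W^{1,\infty}})\|u-1\|_{H^k},
\]
Duhamel's formula gives a smooth solution for as long as $\|u\|_{W^{1,\infty}}$ stays bounded. The computation leading to \eqref{energy} shows that its energy does not increase. Kato's inequality for $m_t+(\omega m)_x=\varepsilon m_{xx}$ shows that $\|m^-\|$ does not increase. So \eqref{bounds} holds uniformly in $t$ and $\varepsilon$, and the solution is global. As $v$ is bounded in $L^\infty_tBV_{loc}$ and $v_t$ is bounded in $L^\infty_tW^{-1,1}_{loc}$, a subsequence converges in $C_{loc}([0,\infty);H^1_{loc})$ as $\varepsilon\to0$. The limit satisfies \eqref{weak} and \eqref{bounds}. It satisfies \eqref{entropy} because $\varepsilon\eta'(v)v_{xx}\le\varepsilon\eta(v)_{xx}$.

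By \eqref{bounds} and the equation, $v$ is Lipschitz in $t$ with values in $L^1_{loc}$. Each term of \eqref{entropy} is thus a bounded function of $t$ with values in the locally finite measures, so $\nu=\nu(t)\,dt$. Testing \eqref{energy} with widening cut-off functions gives the identity in \eqref{diss}. In particular $\cE$ is continuous, and so $u-1\in C([0,\infty);H^1)$. The inequality in \eqref{diss} follows by applying \eqref{entropy} to $\frac12\|\eta''\|_{L^\infty(-M,M)}\xi^2\pm\eta$, which are convex on the range of $v$.

\emph{Uniqueness.} Let $u,\tilde u$ be entropy solutions. On a bounded time interval both satisfy \eqref{bounds}. For every constant $k$, \eqref{entropy} gives
\[
|v-k|_t+u^2|v-k|_x-\tfrac13|v^3-k^3|_x\le\sgn(v-k)S .
\]
The same holds for $\tilde v$, where replacing $\tilde u^2$ by $u^2$ costs at most $|u^2-\tilde u^2||\tilde v_x|$. Doubling of variables \cite{Kr} yields
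\[
|v-\tilde v|_t+u^2|v-\tilde v|_x-\tfrac13|v^3-\tilde v^3|_x\le|S-\tilde S|+|u^2-\tilde u^2||\tilde v_x| .
\]
Put $w=|u-\tilde u|+|v-\tilde v|$. Then $|S-\tilde S|+|(u-\tilde u)_t|\lesssim w+K*w$. On each unit interval, $\int|u-\tilde u|\,d|\tilde v_x|\le M\sup|u-\tilde u|\le M\int w$. Therefore $\frac{d}{dt}\int e^{-|x|/2}w\lesssim\int e^{-|x|/2}w$, and Gronwall's inequality finishes the proof.
\end{proof}

\subsection{Transformation of the Lax pair}\label{subgauge}

Define
\[
E(\xi)=e^{\lambda\xi J}\sigma_3,\qquad Z(\xi)=\xi^2E(\xi)+2\lambda^{-2}\big(\xi E'(\xi)-E(\xi)\big).
\]
For smooth solutions, the substitution $\Psi=e^{\lambda vJ/2}\Phi$ turns \eqref{lax} into
\begin{equation}\label{AB}
\begin{aligned}
\Psi_x&=A\Psi,& A&=\tfrac12\big(\lambda uJ-E(v)\big),\\
\Psi_t&=B\Psi,& B&=\tfrac12\big(u^2E(v)-Z(v)\big)-\Big(\frac\lambda2\big(\tfrac13u^3+P\big)+\frac u\lambda\Big)J .
\end{aligned}
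\end{equation}
We take \eqref{AB} as the Lax pair of an entropy solution. For $\lambda\ne0$ the matrices $A,B$ are bounded and traceless, and they are real for real $\lambda$. Let $\cT(t;x,x')$ be the transfer matrix of $\Psi_x=A\Psi$ from $x'$ to $x$. It is locally Lipschitz in all variables.

\begin{Proposition}\label{procurv}
The curvature $F=A_t-B_x+[A,B]$ equals $\frac12\mu_E$. In particular $|F|\lesssim|\lambda|^2\nu$. For $x,x'$ outside a null set and almost every $t$,
\begin{equation}\label{duhamel}
\partial_t\cT(x,x')=B(x)\cT(x,x')-\cT(x,x')B(x')+\int_{x'}^x\cT(x,s)\,F(t,ds)\,\cT(s,x').
\end{equation}
\end{Proposition}

\begin{proof}
We have $E'=\lambda JE$, $E''=-\lambda^2E$ and $Z'=\xi^2E'$. Thus $(E,Z)$ is a matrix of pairs $(\eta,\zeta)$ as in \eqref{entropy}, and \eqref{weak} gives
\[
A_t-B_x=\lambda^{-1}vJ-\tfrac12SE'(v)-uvE(v)+\tfrac12\mu_E .
\]
From $[J,E]=2\lambda^{-1}E'$, $[J,E']=-2\lambda E$ and $[E,E']=-2\lambda J$ we find
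\[
[A,B]=-\lambda^{-1}vJ+\tfrac12SE'(v)+uvE(v).
\]
So $F=\frac12\mu_E$, and the bound follows from \eqref{diss}.

For smooth $A,B$, formula \eqref{duhamel} follows from $\partial_t\cT=\int\cT A_t\cT\,ds$ and $\partial_s(\cT B\cT)=\cT(B_s-[A,B])\cT$. In general, mollify $A$ and $B$ in $(t,x)$. The curvature of the mollified pair is the mollification of $F$ plus a term tending to zero in $L^1_{loc}$. The transfer matrices converge locally uniformly. Along a subsequence, the mollifications of $B$ converge in $L^1_{loc}$ on almost every vertical line, and $\nu$ charges at most countably many such lines. We may thus pass to the limit in the time-integrated formula. By continuity in $\lambda$, one null set serves for all $\lambda$.
\end{proof}

At $u\equiv1$ the pair is $A_0=\frac12(\lambda J-\sigma_3)$, $B_0=-c(\lambda)A_0$, and
\begin{equation}\label{ABdecay}
|A-A_0|\lesssim|u-1|+|v|,\qquad |B-B_0|\lesssim|u-1|+|v|+|P-\tfrac23| .
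\end{equation}
For $\lambda\in\CC\setminus\Sigma$ put
\[
\kappa=\tfrac12\sqrt{1-\lambda^2},\quad \re\kappa>0,\qquad z=\frac{\lambda}{1+2\kappa},\qquad f_+=\binom1z,\qquad f_-=\binom z1 ,
\]
so that $A_0f_\pm=\mp\kappa f_\pm$. Since $A-A_0\in L^2\cap L^\infty$, the standard contraction argument for exponential dichotomies \cite{Co} shows that $\Psi_x=A\Psi$ has, up to a factor, exactly one solution $\psi_\pm$ which is bounded at $\pm\infty$. This \emph{Weyl solution} decays exponentially there, and its direction tends to that of $f_\pm$. Locally it can be chosen analytic in $\lambda$ and continuous in $t$, with uniform decay. The zeros of $\det(\psi_+,\psi_-)$ in $\CC\setminus\Sigma$ are the \emph{eigenvalues}; $\lambda=0$ is not one. The diagonal Green matrix
\begin{equation}\label{green}
\Gamma(\lambda;x)=\frac{\psi_+\psi_-^T+\psi_-\psi_+^T}{2\det(\psi_+,\psi_-)}
\end{equation}
satisfies
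\begin{equation}\label{sym}
\det\Gamma=-\tfrac14,\qquad\Gamma(\bar\lambda)=\overline{\Gamma(\lambda)},\qquad\Gamma(-\lambda)=-\sigma_3\Gamma(\lambda)\sigma_3 .
\end{equation}

\section{Limit solutions}\label{seclimit}

Let $t_n\to\infty$ and $x_n\in\R$. By \eqref{bounds}, a subsequence of $u(t_n+\cdot,x_n+\cdot)$ converges in $C_{loc}(\R;H^1_{loc})$. We call its limit $\tilde u$ a \emph{limit solution}, and each $\tilde u(t,\cdot)$ a \emph{limit profile}. A limit solution satisfies the equation in \eqref{weak} and the bounds \eqref{bounds} for all $t\in\R$. Since $\nu$ has finite mass, \eqref{diss} shows that all its measures $\mu_\eta$ vanish. By Proposition \ref{procurv}, every solution of $\Psi_x=A\Psi$ at $t=0$ then extends to a locally Lipschitz solution of both equations \eqref{AB}. Since $B$ is bounded, Weyl solutions remain Weyl solutions under this extension.

The aim of this section is the following Liouville theorem. In its proof we drop the tildes.

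\begin{lemma}\label{lemliou}
For every limit solution, $v$ is continuous on $\R^2$ and $m\ge0$.
\end{lemma}

\subsection{Particle paths}

By \eqref{weak} there is a $C^1$ function $W$ with $W_x=u$ and $W_t=-\frac13u^3-P$. Note that $W_t+\omega W_x=S$. Put
\[
y=W-v,\quad\text{so that } y_x=m,\qquad\text{and}\qquad Y(t,x)=m^-(t)((-\infty,x]).
\]

\begin{Proposition}\label{propart}
The function $v$ is continuous. Through every point of $\R^2$ passes a $C^1$ curve $x(t)$, $t\in\R$, with $\dot x=\omega$, along which $y$ and $Y$ are constant.
\end{Proposition}

\begin{proof}
We use the chain rule and the coarea formula for $BV$ functions \cite{AFP}. At $\mathcal H^1$-almost every jump point of $v\in BV_{loc}(\R^2)$, with traces $v_\pm$ and unit normal $(n_t,n_x)$, the equations $\mu_\eta=0$ give
\[
\int_{v_-}^{v_+}\eta'(\xi)\big(n_t+(u^2-\xi^2)n_x\big)\,d\xi=0\qquad\text{for all }\eta .
\]
This is impossible, so $Dv$ has no jump part. The chain rule gives $v_t+\omega v_x=S$, that is, $y_t+\omega y_x=0$. By the coarea formula we obtain the kinetic equation (compare \cite{LPT})
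\[
(\partial_t+\omega^\xi\partial_x)\mathbf 1_{\{y>\xi\}}=0,\qquad \omega^\xi=u^2-\min\{(W-\xi)^2,M^2\}.
\]
The velocity $\omega^\xi$ is bounded and Lipschitz in $(t,x,\xi)$. Let $\varphi^\xi_{t,s}$ be its flow. The bi-Lipschitz map $(x,\xi)\mapsto(\varphi_{t,s}^\xi(x),\xi)$ carries the subgraph of $y(s)$ onto that of $y(t)$ up to a null set. This holds for all $s,t$, since $y\in C(\R;L^1_{loc})$. Hence it carries the graph of $y(s)$, completed by vertical segments at jumps, onto the completed graph of $y(t)$.

Suppose that $y(s)$ jumps at $x_0$, say upwards from $\xi_1$ to $\xi_2$. The image of this segment is an arc of the completed graph of $y(t)$, with the subgraph on its right. So $\xi\mapsto\varphi^\xi_{t,s}(x_0)$ is nondecreasing on $[\xi_1,\xi_2]$, both for $t>s$ and for $t<s$. Differentiating at $t=s$, we find that $u^2-(W-\xi)^2$ is constant in $\xi\in[\xi_1,\xi_2]$, which is false. Thus each $y(s)$ is continuous. The graphs move horizontally at bounded speed, so $y$ is jointly continuous.

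Finally, $x\mapsto\varphi_{t,s}^{y(s,x)}(x)$ is an increasing homeomorphism of $\R$ which transforms $y(s)$ into $y(t)$. It therefore preserves the negative variation $Y$. Its trajectories are the required curves.
\end{proof}

We call these curves particle paths. Along them $\dot v=S$. Solutions $\Psi$ of \eqref{AB} are now $C^1$, and $B+\omega A=\frac\lambda2SJ+e^{\lambda vJ/2}Ve^{-\lambda vJ/2}$. Hence $\Phi=e^{-\lambda vJ/2}\Psi$ satisfies
\begin{equation}\label{phieq}
d\Phi=\tfrac12(\lambda J\,dm-\sigma_3\,dx)\Phi\quad\text{at fixed }t,\qquad \dot\Phi=V\Phi\quad\text{along particle paths}.
\end{equation}

\subsection{Positivity of the momentum}

\begin{proof}[Proof of Lemma \ref{lemliou}]
Suppose that $m^-(0)\ne0$. Put $q_0=e^{-\ell}/2$. By \eqref{pq} and \eqref{ell}, $q\ge e^{-\ell}-Y$, so
\begin{equation}\label{qpos}
q\ge q_0\quad\text{wherever }Y\le q_0 .
\end{equation}
Take $\lambda=i\sigma$ with $\sigma>0$, and let $\Psi=\psi_-$ solve both equations \eqref{AB}. We can normalize it so that $\Phi=(i(w_+-w_-),w_++w_-)^T$ with real $w_\pm$. Then \eqref{phieq} gives $dw_\pm=\frac12w_\mp dx\pm\frac\sigma2w_\pm dm$. Near $x=-\infty$ the functions $w_\pm$ have the same sign, because $z(i\sigma)/i\in(0,1)$. The equations for $e^{\mp\sigma y/2}w_\pm$ show that they keep this sign for all $x$. So $\phi=\log(w_+/w_-)$ is continuous on $\R^2$, $\sinh\phi(t,-\infty)=\sigma$, and \eqref{phieq} becomes
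\begin{equation}\label{ric}
d\phi=\sigma\,dm-\sinh\phi\,dx,\qquad \dot\phi=\frac2\sigma(u-v\cosh\phi)-\frac2{\sigma^2}\sinh\phi .
\end{equation}
The first equation says that $(\phi+\sigma v)_x=\sigma u-\sinh\phi$. This is negative when $\phi+\sigma v>2\sigma M$. Hence $\phi\le3\sigma M$.

\emph{Step 1.} Since $Y(0,\cdot)$ is continuous and not identically zero, there are $x'<x''$ with $Y(0,x'')<q_0$ and $y(0,x')>y(0,x'')$. Choose $h>0$ such that $y(0,\cdot)-y(0,x'')\ge h$ on $[x'-h,x']$. Suppose that $\phi(0,\cdot)\ge0$ on $(-\infty,x'']$. Then \eqref{ric} gives $\phi\ge\sigma h$ on $[x'-h,x']$. Integrating \eqref{ric} over this interval gives $h\sinh(\sigma h)\le C\sigma$. We fix $\sigma$ so large that this fails. Then
\[
Y_*(t):=\inf\{Y(t,x):\phi(t,x)\le0\}\qquad\text{satisfies}\qquad Y_*(0)<q_0 .
\]

\emph{Step 2.} By \eqref{ric} there is $\delta>0$ such that $\dot\phi\ge\delta$ whenever $q\ge q_0$ and $|\phi|\le\delta$. Suppose that $Y_*(t)<q_0$. On the particle path through the first zero of $\phi(t,\cdot)$ we have $Y=Y_*(t)$, and so $q\ge q_0$ by \eqref{qpos}. At time $t-1$ this path is therefore at a point $x_1$ where $\phi\le-\delta$. Let $x_0$ be the last zero of $\phi(t-1,\cdot)$ to the left of $x_1$. On $(x_0,x_1)$ we have $d\phi\ge-\sigma\,dm^-$, so $m^-((x_0,x_1))\ge\delta/\sigma$. Consequently
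\[
Y_*(t-1)\le Y(t-1,x_0)\le Y_*(t)-\delta/\sigma .
\]
Iteration contradicts $Y_*\ge0$. This proves Lemma \ref{lemliou}.
\end{proof}

\section{Direct scattering transform}\label{secdirect}

\subsection{The Weyl and Jost functions}

Fix $R\ge2$ and let $|\lambda|\le R$. Let $\Omega$ be the upper half of a sufficiently small disc centered at some $\lambda_*\in(0,R)\setminus\{1\}$, and let $I$ be its diameter. If $\lambda_*>1$, we continue $\kappa$ and $z$ analytically from $\Omega$ across $I$, where $\kappa\in i\R$, $|z|=1$ and $\im z>0$. In that case the \emph{Jost functions} with cut-off $X<\infty$ are the nonzero solutions $\psi_\pm$ of $\Psi_x=A\Psi$ on $[-X,X]$ with $\psi_\pm(\pm X)\in\CC f_\pm$, for $\lambda\in\overline\Omega$. We regard the Weyl solutions as the case $X=\infty$. In both cases $\Gamma$ is defined by \eqref{green}, and we write
\[
\psi_+=\alpha f_++\beta f_- .
\]

\begin{lemma}\label{lemdef}
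There is $t_R\ge0$, equal to $0$ if $m_0\ge0$, such that the following hold for $u(t)$, $t\ge t_R$, and for all limit profiles, with constants independent of $t$, $X$ and the profile.
\begin{itemize}
\item[(a)] If $\im\lambda>0$, then $\im\tr\Gamma>0$, and for $x'$ between $x$ and $\pm X$,
\begin{equation}\label{weyl}
|\psi_\pm(x')|^2\lesssim\frac{|\psi_\pm(x)|^2}{\im\lambda},\qquad |\psi_+(x)||\psi_-(x)|\lesssim\frac{|\det(\psi_+,\psi_-)|}{\im\lambda}.
\end{equation}
For Jost functions, $|\alpha|\asymp|\psi_+|$ on $\overline\Omega$.
\item[(b)] The eigenvalues in $|\lambda|\le R$ are real and simple. At an eigenvalue, with $\psi_+=\psi_-=\Psi$ real,
\begin{equation}\label{norming}
-\partial_\lambda\det(\psi_+,\psi_-)=-\int_\R\det(\Psi,\partial_\lambda A\,\Psi)\,dx\asymp\|\Psi\|_{L^2}^2 .
\end{equation}
\item[(c)] For a limit profile, $G=e^{-\lambda vJ/2}\Gamma e^{\lambda vJ/2}$ satisfies $\im(e^TGe)\ge0$ for all $e\in\R^2$ and $\im\lambda>0$.
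\end{itemize}
\end{lemma}

\begin{proof}
Let $v^\sharp$ be the mollification of $v$ at scale $\varepsilon$ by a nonnegative kernel, and put $m^\sharp=u-v^\sharp_x$. This differs by $O(\varepsilon)$ from the mollification of $m$. By Lemma \ref{lemliou} and compactness, $m^\sharp\ge-C\varepsilon$ on $\R$ for all limit profiles, and for $u(t)$ once $t$ is large in terms of $\varepsilon$. If $m_0\ge0$, this holds for all $t$. On each interval of length $\ell$, \eqref{bounds} and \eqref{ell} give
\[
\int m^\sharp\ge1,\qquad\int|m^\sharp|\le C,\qquad\int|v-v^\sharp|\le C\varepsilon .
\]
If $\Psi_x=A\Psi$, then $\Phi=e^{-\lambda v^\sharp J/2}\Psi$ solves $\Phi_x=A^\sharp\Phi$, where $A^\sharp=\frac12(\lambda m^\sharp J-E(v-v^\sharp))$. Moreover $|\Phi(x')|\asymp|\Psi(x)|$ for $|x-x'|\le\ell$, uniformly in $\varepsilon$. We can therefore fix $\varepsilon$, and then $t_R$, so that every function of the form $H=(m^\sharp+O(|v-v^\sharp|))|\Phi|^2$ satisfies
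\begin{equation}\label{block}
|\Psi(x)|^2\lesssim\int_x^{x+\ell}H\le\int_x^{x+\ell}|H|\lesssim|\Psi(x)|^2 .
\end{equation}

We have $[\Phi]_x=\det(\bar\Phi,(\im A^\sharp)\Phi)=-\frac12(\im\lambda)H$ with such an $H$. Summing \eqref{block} over consecutive intervals gives
\begin{equation}\label{cone}
\pm[\Phi_\pm(x)]\gtrsim\im\lambda\,|\psi_\pm(x')|^2\qquad\text{for }x'\text{ between }x\text{ and }\pm X .
\end{equation}
For Jost functions the last, incomplete interval needs a separate argument. If $\Omega$ is small, then $\pm[e^{-\lambda\xi J/2}f_\pm]\gtrsim1$ for $|\xi|\le M$. By the upper bound in \eqref{block}, it follows that $\pm[\Phi_\pm]\gtrsim|\psi_\pm|^2$ within distance $\ell$ of $\pm X$.

The first inequality in \eqref{weyl} follows from \eqref{cone}. For unit vectors, $|[f]-[g]|\lesssim|\det(f,g)|$. Applying this to the directions of $\Phi_+$ and $\Phi_-$ gives the second inequality. Applying it to those of $\Phi_+$ and $e^{-\lambda v^\sharp J/2}f_-$ gives $|\alpha|\gtrsim|\psi_+|$. For a real unit vector $e$,
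\[
\frac{(e\cdot\Phi_+)(e\cdot\Phi_-)}{\det(\Phi_+,\Phi_-)}=\frac1{s_--s_+},\qquad s_\pm=\frac{\det(e,\Phi_\pm)}{e\cdot\Phi_\pm},
\]
and $\pm\im s_\pm>0$ by \eqref{cone}. So this quantity has positive imaginary part. The trace of $\Gamma$ is unchanged by the gauge transformation, which proves (a). For a limit profile we may let $\varepsilon\to0$ and then $R\to\infty$, which proves (c).

By \eqref{weyl} the eigenvalues are real. The identity in \eqref{norming} follows by integrating the $x$-derivatives of $\det(\partial_\lambda\psi_+,\psi_-)$ and $\det(\psi_+,\partial_\lambda\psi_-)$ over the two half-lines. It holds equally with $(\Phi,A^\sharp)$ in place of $(\Psi,A)$. Since $-2\det(\Phi,\partial_\lambda A^\sharp\Phi)$ is of the form $H$, part (b) follows from \eqref{block}.
\end{proof}

Suppose that $u(t_n,x_n+\cdot)$ converges to a limit profile $\tilde u$. By \eqref{weyl}, every limit of the functions $\psi_\pm(t_n,x_n+\cdot)/|\psi_\pm(t_n,x_n)|$ is bounded at $\pm\infty$, and so is a Weyl solution of $\tilde u$. Hence
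\begin{equation}\label{greenconv}
\Gamma(\lambda;t_n,x_n)\to\tilde\Gamma(\lambda;0)\qquad\text{locally uniformly for }\im\lambda>0 .
\end{equation}
The same holds in $\Omega$ for Jost functions with cut-offs $X_n$, provided $X_n-|x_n|\to\infty$.

The next proposition shows that $\psi_\pm$ grow at the free rate in space and time.

\begin{Proposition}\label{progrowth}
Let $\lambda\in\Omega$. In the setting of Lemma \ref{lemdef},
\begin{equation}\label{beta}
\big\|\beta/|\psi_+|\big\|_{L^2(x,X)}\le C_\lambda\|u-1\|_{H^1(x,X)} .
\end{equation}
Suppose further that this setting holds at all times $\tau$ between $0$ and $t$, that $\psi_\pm$ are locally Lipschitz, and that $|\partial_\tau\psi_\pm-B\psi_\pm|\le C_\lambda g(\tau)|\psi_\pm|$ almost everywhere, with $\|g\|_{L^1}\le C$. If $L=1+|t|+|x|\le X$, then
\begin{equation}\label{growth}
\Big|\log\frac{|\psi_\pm(t,x)|}{|\psi_\pm(0,0)|}\pm\re\big(\kappa\,(x-c(\lambda)t)\big)\Big|\le C_\lambda\sqrt L .
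\end{equation}
\end{Proposition}

\begin{proof}
We have $\beta_x=\kappa\beta+O(|A-A_0||\psi_+|)$, and $\beta$ vanishes at $X$. By \eqref{weyl},
\[
|\beta(x)|\le C_\lambda|\psi_+(x)|\int_x^Xe^{-(x'-x)\re\kappa}|A-A_0|\,dx' .
\]
Since $\re\kappa\gtrsim\im\lambda$, Young's inequality gives \eqref{beta}. Together with \eqref{ABdecay}, this shows that
\[
\partial_x\log|\psi_+|=-\re\kappa+e_1,\qquad\partial_t\log|\psi_+|=\re(c\kappa)+e_2+O(C_\lambda g),
\]
where $\|e_1(\tau)\|_{L^2}+\|e_2(\tau)\|_{L^2}\le C_\lambda$. Integrate along the polygon $(0,0)\to(0,x')\to(t,x')\to(t,x)$ and average over $x'\in[0,L]$. The Cauchy-Schwarz inequality bounds the error by $C_\lambda\sqrt L$. The proof for $\psi_-$ is symmetric.
\end{proof}

\subsection{The discrete spectrum}

In this subsection $R=2$. We normalize real eigenfunctions so that the two equal quantities in \eqref{norming} are $1$. Then $\|\Psi\|_{L^\infty}\lesssim\|\Psi\|_{L^2}\asymp1$, and at the eigenvalue $\lambda_0$ the principal part of $\tr\Gamma$ is $|\Psi(x)|^2/(\lambda_0-\lambda)$. Inverting $\partial_x-A_0$ gives
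\begin{equation}\label{conv}
|\Psi|\lesssim e^{-\kappa|\cdot|}*\big(|A-A_0||\Psi|\big),\qquad\text{and hence}\qquad 1\lesssim\|\Psi\|_{L^2}\lesssim\|\Psi\|_{L^\infty},
\end{equation}
uniformly for eigenvalues in a compact subset of $(0,1)$. Let $\Psi_j(t)$ be the normalized eigenfunction of $u(t)$ at $\lambda_j(t)<1$.

\begin{lemma}\label{lemeig}
For $t\ge s\ge t_R$ and every $j$,
\begin{equation}\label{eigvar}
\big|\lambda_j(t)^{-1}-\lambda_j(s)^{-1}\big|\le C\big(\cE(s)-\cE(t)\big),
\end{equation}
with $C$ independent of $j$. Thus $\lambda_j(t)\to\lambda_j^\infty\in(0,1]$, and $\lambda_j^\infty\to1$ as $j\to\infty$.
\end{lemma}

\begin{proof}
By Hurwitz's theorem and Lemma \ref{lemdef}(b), each $\lambda_j$ is continuous. On a compact time interval where $\lambda_j<1$, we can choose $\Psi_j(t)$ continuous in an exponentially weighted supremum norm. Integrating $\partial_x\det(\Psi_j(t'),\Psi_j(t))$ gives
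\[
\int_\R\det\Big(\Psi_j(t'),\big(A(\lambda_j(t');t')-A(\lambda_j(t);t)\big)\Psi_j(t)\Big)dx=0 .
\]
The measures $A_t$ are uniformly bounded on unit intervals. So this identity and the normalization show that $\lambda_j$ is Lipschitz, and that for almost every $t$
\[
\dot\lambda_j=\int_\R\det(\Psi_j,A_t\Psi_j)=\int_\R\det(\Psi_j,F\Psi_j).
\]
The second equality holds because $\det(\Psi_j,(B_x-[A,B])\Psi_j)=\partial_x\det(\Psi_j,B\Psi_j)$. Hence $|\dot\lambda_j|\lesssim\lambda_j^2\|\nu(t)\|$, and \eqref{eigvar} follows from \eqref{diss}. Finally, $\lambda_j(s)\to1$ as $j\to\infty$ for each $s$, and the right side of \eqref{eigvar} is small for large $s$.
\end{proof}

The set $\Lambda=\{\lambda_j^\infty\}\cap(0,1)$ is thus discrete in $(0,1)$. For $\lambda_0\in\Lambda$ and large $t$ put
\[
D(t,x)=\sum_{j:\ \lambda_j^\infty=\lambda_0}|\Psi_j(t,x)|^2 .
\]
For a limit solution, put $\tilde D(t,x)=|\tilde\Psi(t,x)|^2$ if $\tilde u(t)$ has a normalized eigenfunction $\tilde\Psi(t)$ at $\lambda_0$, and $\tilde D(t,x)=0$ otherwise. By \eqref{greenconv}, the boundary measures of the positive harmonic functions $\im\tr\Gamma$ converge vaguely on $(0,1)$. Therefore the positive eigenvalues of every limit profile belong to $\Lambda$, and
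\begin{equation}\label{Dconv}
D(t_n+t,x_n+x)\to\tilde D(t,x)\qquad\text{for all }(t,x).
\end{equation}

\begin{lemma}\label{lemspeed}
If $u(t_n,x_n+\cdot)$ converges to a limit profile with an eigenvalue $\lambda_0\in(0,1)$, then $x_n/t_n\to c(\lambda_0)$. In particular, a limit profile has at most one eigenvalue in $(0,1)$.
\end{lemma}

\begin{proof}
Put $c_0=c(\lambda_0)$. By \eqref{conv} there is $\delta_0>0$ such that $\sup_x|\tilde\Psi|^2>2\delta_0$ for every limit profile with eigenvalue $\lambda_0$.

\emph{Step 1.} Let $\tilde u$ be a limit solution with $\tilde D(0,0)>0$. Choose its Weyl solutions at $t=0$ to be analytic near $\lambda_0$, real for real $\lambda$, and equal to $\tilde\Psi(0)$ at $\lambda_0$. Extend them in time by \eqref{AB}. Their Wronskian does not depend on $t$. So by \eqref{norming}, their common value at $\lambda_0$ is the normalized eigenfunction $\tilde\Psi(t)$ for all $t$. Choose $\xi_t$ with $\tilde D(t,\xi_t)\ge2\delta_0$, and let $L=1+|t|+|\xi_t|$. The functions
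\[
h_t^\pm(\lambda)=L^{-1}\Big(\log|\psi_\pm(\lambda;t,\xi_t)|\pm\re\big(\kappa\,(\xi_t-c(\lambda)t)\big)\Big)
\]
are subharmonic and uniformly bounded near $\lambda_0$. By \eqref{growth} they tend to zero off the real axis as $t\to-\infty$. The mean value inequality gives $\limsup h_t^\pm(\lambda_0)\le0$. Since $|\psi_\pm(\lambda_0;t,\xi_t)|^2\ge2\delta_0$, we get $(\xi_t-c_0t)/L\to0$. That is, $\xi_t/t\to c_0$.

\emph{Step 2.} Fix $\varepsilon>0$ and $0<\delta\le\delta_0$. We claim that there is $t_0$ with the following property. If $t\ge t_0$ and $D(t,x)\ge\delta$, then there is $(t',x')$ with
\[
t/2\le t'\le t-1,\qquad|x-x'-c_0(t-t')|\le\varepsilon(t-t'),\qquad D(t',x')\ge\delta .
\]
Otherwise, take counterexamples $(s_n,y_n)$ with $s_n\to\infty$ and pass to a limit solution. By \eqref{Dconv} and Step 1, the points $(s_n+t,y_n+\xi_t)$ have all three properties for a fixed, sufficiently negative $t$ and large $n$. This is a contradiction.

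Applying the claim repeatedly, we reach a point with $t_0/2\le t'<t_0$ and $D(t',x')\ge\delta$. Such points form a bounded set, by \eqref{conv} and the continuity of $u-1$ in $H^1$. Hence $D(t,x)\ge\delta$ implies $|x-c_0t|\le\varepsilon t+C(\varepsilon,\delta)$. By \eqref{Dconv} this applies to $(t_n,x_n)$ for some $\delta>0$, which proves the first assertion. The second follows because $c$ is injective on $(0,1)$.
\end{proof}

\section{The continuous spectrum}\label{seccont}

In this section we show that limit profiles are reflectionless.

\begin{lemma}\label{lemrefl}
For every limit profile and every $x$, the matrix $\tilde\Gamma(\lambda+i0;x)$ is purely imaginary for almost every $\lambda\in\Sigma$.
\end{lemma}

The proof follows four propositions. By \eqref{sym} and the reality of the transfer matrix, it suffices to treat $x=0$ and $\lambda>1$. Let the profile be the limit of $u(t_n,x_n+\cdot)$, and put
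\[
L_n=1+t_n+|x_n|,\qquad\theta_n(\lambda)=\kappa\,(x_n-c(\lambda)t_n).
\]
Along a subsequence, $\theta_n/L_n$ converges to a nonconstant analytic function $\Theta$. Its critical points are isolated, so it is enough to work near a point $\lambda_*>1$ with $\Theta'(\lambda_*)\ne0$. Each $\theta_n$ is imaginary on $I$. Hence, for small $\Omega$ and large $n$,
\begin{equation}\label{sign}
\re\theta_n\gtrsim L_n\im\lambda\quad\text{in }\Omega,\qquad\text{or}\qquad-\re\theta_n\gtrsim L_n\im\lambda\quad\text{in }\Omega,
\end{equation}
the alternative being the same for all $n$. We take $R>\lambda_*+1$ and shift time so that $t_R=0$. We shall shrink $\Omega$ finitely many times without changing notation.

\subsection{Scattering map}

Multiply both $f_\pm$ by $z^{-1/2}$, so that $f_-=\bar f_+$ on $I$. Then $\Delta=\det(f_+,f_-)$ is imaginary on $I$. Let $A_{11}$ and $A_{12}$ be the entries in the first row of $A$ in the basis $(f_+,f_-)$. Then $A_{11}$ is imaginary on $I$, and $|A_{12}|\lesssim|A-A_0|$. We normalize the Jost functions by
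\begin{equation}\label{normal}
\psi_\pm(t,\pm X)=\exp\Big(\pm c\kappa t\pm\int_0^{\pm X}A_{11}(0,x')\,dx'\Big)f_\pm .
\end{equation}
Since $\alpha_x=A_{11}\alpha+A_{12}\beta$, we have
\begin{equation}\label{alpha}
\alpha(t,x)=\exp\Big(c\kappa t+\int_0^XA_{11}(0,\cdot)-\int_x^XA_{11}(t,\cdot)+h(t,x)\Big),\qquad h=-\int_x^XA_{12}\frac\beta\alpha .
\end{equation}
Put $a(t)=\det(\psi_+,\psi_-)/\Delta$. On $I$, the conjugate $\bar\psi_+$ is also a solution, and the constancy of Wronskians gives
\begin{equation}\label{scatt}
\psi_-=a\bar\psi_++b\psi_+,\qquad|a|^2-|b|^2=1,\qquad|\alpha|^2-|\beta|^2=1,\qquad|a|=|\alpha(t,-X)| .
\end{equation}
The transmission and reflection coefficients are $T=1/a$ and $r=b/a$. For a real unit vector $e$ put $g=\Delta\,e^T\Gamma e=T(e\cdot\psi_+)(e\cdot\psi_-)$. By \eqref{scatt}, on $I$,
\begin{equation}\label{gid}
g=|e\cdot\psi_+|^2+r\,(e\cdot\psi_+)^2=|e\cdot\psi_-|^2-\frac{\bar b}{a}(e\cdot\psi_-)^2,\qquad
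\re g=\frac{|e\cdot\psi_+|^2+|e\cdot\psi_-|^2}{2|a|^2}.
\end{equation}

\begin{Proposition}\label{prosum}
After shrinking $\Omega$, we have, uniformly in $t\ge0$ and $|x|\le X<\infty$,
\begin{gather}
\|\re h(t,x)\|_{L^1(I)}+\|h(t,x)\|_{L^{1/2}(I)}\lesssim\|u(t)-1\|^2_{H^1(x,\infty)},\label{sum1}\\
\int_I\log|a(t)|\,d\lambda+\int_I|T(t)|^2\big(|\psi_+(t,x)|^2+|\psi_-(t,x)|^2\big)d\lambda\lesssim1 .\label{sum2}
\end{gather}
\end{Proposition}

\begin{proof}
Let $f$ be analytic on $\overline\Omega$, with $\re f\ge0$ on $I$ and $|f|\le\gamma C_\lambda$. Let $\chi$ be a high power of the quadratic polynomial that is positive on $I$ and vanishes at its ends. Then $|\chi f|\lesssim\gamma$ on the arc of $\partial\Omega$, and Cauchy's theorem gives $\int_I\chi\re f\lesssim\gamma$. Kolmogorov's theorem \cite{Ga} states that $\|k\|_{H^{1/2}}\lesssim\|\re k\|_{L^1}+|k(0)|$ for bounded analytic $k$ in the unit disc, where $H^{1/2}$ is the Hardy space. Apply it to $\chi f$ through a conformal map. On a smaller interval we obtain $\|\re f\|_{L^1}+\|f\|_{L^{1/2}}\lesssim\gamma$.

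First take $f=h$. Here $\re h=\log|\alpha|\ge0$ on $I$, and by \eqref{beta} we may take $\gamma=\|u-1\|^2_{H^1(x,\infty)}$. This gives \eqref{sum1} and, with $x=-X$, the bound for $\log|a|$. Next take $f=g$. By \eqref{weyl} we may take $\gamma=1$, and \eqref{gid} gives the rest of \eqref{sum2}.
\end{proof}

\begin{Proposition}\label{procut}
For fixed $s\ge0$, the functions $T(s)$ and $r(s)$ converge in $L^1(I)$ as $X\to\infty$.
\end{Proposition}

\begin{proof}
They are bounded by $1$, so it suffices to show that $\psi_\pm(s,0)$ converge in measure on $I$. We treat $\psi_+$. We have $A-A_0=\frac\lambda2(u-1)J-\frac12vE'(0)+O(v^2)$, and by \eqref{weak}
\[
\int_0^X(u(0)-u(s))\,dx=\int_0^s\big[\tfrac13u^3+P\big]_{x=0}^{x=X}\,dt .
\]
Hence $\int_0^X(A_{11}(0,\cdot)-A_{11}(s,\cdot))$ converges uniformly on $I$ as $X\to\infty$. By \eqref{sum1}, $h(s,X')\to0$ in measure as $X'\to\infty$, uniformly in $X>X'$. In view of \eqref{alpha} and \eqref{scatt}, there are unimodular functions $e_{X'}(\lambda)$, independent of $X$, such that $\psi_+(s,X')-e_{X'}f_+\to0$ in the same sense.

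The norm of $\cT(s;0,X')$ is comparable to $|\alpha(s,0)|$ computed with cut-off $X'$. By \eqref{sum1}, its logarithm is bounded in $L^1(I)$ uniformly in $X'$. So $\psi_+(s,0)-e_{X'}\cT(s;0,X')f_+$ also tends to zero in measure, uniformly in $X>X'$. Thus $\psi_+(s,0)$ is Cauchy in measure.
\end{proof}

\subsection{Time evolution}

The function $w=|u-1|+|v|+|P-\frac23|$ belongs to $L^2([0,t_n]\times\R)$. We can therefore choose $X_n\ge2L_n$, with $\pm X_n$ outside the null set of Proposition \ref{procurv}, such that $\int_0^{t_n}w(t,\pm X_n)\,dt\le1/n$. From now on $X=X_n$. On $[-X,X]$ define
\[
F^n=F+(B-B_0)(\delta_X-\delta_{-X}),\qquad\nu^n=\nu+w\,(\delta_X+\delta_{-X}),
\]
so that $|F^n|\lesssim\nu^n$. By \eqref{duhamel} and \eqref{normal},
\begin{equation}\label{timeeq}
\partial_t\psi_\pm-B\psi_\pm=\int_{\pm X}^x\cT(x,x')\,F^n(t,dx')\,\psi_\pm(x'),
\end{equation}
where the endpoint $\pm X$ is included. Write $T_n=T(t_n)$ and $r_n=r(t_n)$.

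\begin{Proposition}\label{protime}
The sequences $T_n$ and $r_n$ converge in $L^1(I)$ to limits $T_\infty$ and $r_\infty$, and $T_\infty\ne0$ almost everywhere. In $\Omega$,
\begin{equation}\label{inside}
\big|\log|T_n|\big|\le C_\lambda,\qquad\big|\log|\psi_\pm(t_n,x_n)|\pm\re\theta_n\big|\le C_\lambda\sqrt{L_n}.
\end{equation}
\end{Proposition}

\begin{proof}
On $I$ we have $b=-\det(\bar\psi_+,\psi_-)/\Delta$, and $\bar\psi_+$ satisfies the same equation \eqref{timeeq} as $\psi_+$. Hence
\begin{equation}\label{adot}
\Delta\dot a=\int\det(\psi_+,F^n\psi_-)\quad\text{on }\overline\Omega,\qquad\Delta\dot r=-T^2\int\det(\psi_-,F^n\psi_-)\quad\text{on }I .
\end{equation}
Thus $|\dot T|+|\dot r|\lesssim\int|T|^2(|\psi_+|^2+|\psi_-|^2)\,d\nu^n(t)$ on $I$. Integrating in $\lambda$ first and using \eqref{sum2}, we obtain
\[
\|T_n-T(s)\|_{L^1(I)}+\|r_n-r(s)\|_{L^1(I)}\lesssim\cE(s)-\cE(t_n)+1/n .
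\]
The right side is small for large $s$ and $n$. By Proposition \ref{procut}, $T_n$ and $r_n$ are therefore Cauchy sequences. Fatou's lemma and \eqref{sum2} show that $T_\infty\ne0$ almost everywhere.

Now let $\lambda\in\Omega$. Since $\alpha(0,0)=e^{h(0,0)}$, we have $|\log|\psi_+(0,0)||\le C_\lambda$, and likewise for $\psi_-$. By \eqref{weyl}, $|\log|a(0)||\le C_\lambda$. By \eqref{weyl} and \eqref{adot}, $|\dot a|\le C_\lambda\|\nu^n(t)\||a|$. This proves the first estimate in \eqref{inside}. For $x'\ge x$, expressing $\cT$ through $\psi_\pm$ and using \eqref{weyl} gives
\[
|\cT(x,x')||\psi_+(x')|\lesssim\frac{|\psi_+(x)||\psi_-(x')||\psi_+(x')|+|\psi_-(x)||\psi_+(x')|^2}{|\det(\psi_+,\psi_-)|}\le C_\lambda|\psi_+(x)| ,
\]
and symmetrically for $\psi_-$. So the right side of \eqref{timeeq} is at most $C_\lambda\|\nu^n(t)\||\psi_\pm(x)|$. Proposition \ref{progrowth} gives the second estimate.
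\end{proof}

\subsection{Passage to the limit}

We need two facts from function theory.

\begin{Proposition}\label{profun}
{\rm(a)} Let $f$ and $\theta$ be analytic on $\overline\Omega$, with $f$ free of zeros and $\theta$ imaginary on $I$. Suppose that $\int_I(|f|^2+|\log|f||)\le C$, and that $|\log|f|+\re\theta|\le\gamma C_\lambda$ in $\Omega$ for some $\gamma\ge1$. Then, on a smaller half-disc,
\[
|f|^2\lesssim(\im\lambda)^{-1}\exp\big(-2\re\theta+C\gamma\im\lambda\big).
\]

{\rm(b)} Let $f_n$ be analytic on $\overline\Omega$, with $|f_n|\le C_\lambda$ and $\int_I|f_n|\le C$. Suppose that $f_n\to f$ pointwise in $\overline\Omega\setminus\R$ and $f_n\to f^*$ almost everywhere on $I$. Then $f^*$ is the nontangential limit of $f$ almost everywhere on $I$.
\end{Proposition}

\begin{proof}
(a) Let $\Pi$ be the Poisson integral of $\mathbf 1_I\log|f|$ in the upper half-plane. Then $|\Pi|\lesssim1/\im\lambda$, and $e^{2\Pi}\lesssim1/\im\lambda$ in $\Omega$ by Jensen's inequality. The harmonic function $k=\log|f|+\re\theta-\Pi$ vanishes on $I$, so it extends to the full disc by odd reflection. On a smaller disc, $|\nabla k|\le C\gamma|\im\lambda|^{-C}$. Now $\log|\nabla k|$ is subharmonic and $\log|\im\lambda|$ is integrable. The mean value inequality gives $|\nabla k|\lesssim\gamma$ on a still smaller disc, and so $|k|\lesssim\gamma\im\lambda$ there.

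(b) Take $\chi$ as in Proposition \ref{prosum}. The functions $\chi f_n$ converge almost everywhere on $\partial\Omega$ and are bounded in $L^1$ of harmonic measure. They therefore converge in $L^{1/2}$, and so in the Hardy space $H^{1/2}(\Omega)$. The limit is $\chi f$, and its boundary values on $I$ are $\chi f^*$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemrefl}]
Assume the first alternative in \eqref{sign}. Evaluate $\psi_\pm$, $\alpha$ and $g$ at $(t_n,x_n)$, and put
\[
f_n=T_n^2(e\cdot\psi_+)^2,\qquad g_n=T_ng=T_n^2(e\cdot\psi_+)(e\cdot\psi_-).
\]
Both sequences are bounded in $L^1(I)$ by \eqref{sum2}. By \eqref{gid},
\begin{equation}\label{key}
\im\big(T_n^{-1}g_n\big)=\im\big(r_nT_n^{-2}f_n\big)\qquad\text{on }I .
\end{equation}

Apply Proposition \ref{profun}(a) to $T_n$ with $\theta=0$ and $\gamma=1$, and to $T_n\alpha$ with $\theta=\theta_n$ and $\gamma=\sqrt{L_n}$. The hypotheses follow from \eqref{sum2} and \eqref{inside}, since $|\alpha|\asymp|\psi_+|$ on $\overline\Omega$ and $|\alpha|\ge1$ on $I$. After shrinking $\Omega$, \eqref{sign} and \eqref{weyl} give, for large $n$,
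\[
|T_n|+|g_n|\le C_\lambda,\qquad|f_n|\le C_\lambda e^{-L_n\im\lambda/C}.
\]
Pass to a subsequence along which $T_n$ and $r_n$ converge almost everywhere on $I$, and $T_n$ converges in $\overline\Omega\setminus\R$ to an analytic function $T_*$. By Proposition \ref{profun}(b), $T_*$ has boundary values $T_\infty$. In $\overline\Omega\setminus\R$ we have $f_n\to0$ and, by \eqref{greenconv}, $g_n\to T_*\tilde g$, where $\tilde g=\Delta\,e^T\tilde\Gamma(\cdot;0)e$.

By the theorem of Koml\'os \cite{Ko}, a bounded sequence in $L^1$ has a subsequence all of whose subsequences have almost everywhere convergent Ces\`aro means. We may thus assume that the Ces\`aro means of $f_n$, $g_n$ and $|f_n|+|g_n|$ converge almost everywhere on $I$ to finite limits. By Proposition \ref{profun}(b), the first two limits are $0$ and $T_\infty\tilde g$. Take Ces\`aro means in \eqref{key}. The coefficients converge pointwise to finite limits, and the means of $|f_n|+|g_n|$ are pointwise bounded. Hence $\im\tilde g=0$ almost everywhere on $I$. Since $\Delta$ is imaginary and $e$ is arbitrary, $\tilde\Gamma(\lambda+i0;0)$ is purely imaginary.

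In the second alternative of \eqref{sign}, use $\psi_-$ in place of $\psi_+$ in $f_n$, together with the second formula in \eqref{gid}. The coefficient $\bar b/a=\bar rT/\bar T$ also converges almost everywhere, and the argument is unchanged. This proves Lemma \ref{lemrefl}.
\end{proof}

\section{Soliton resolution}\label{secres}

\subsection{Reconstruction of the limit profiles}

We now identify the limit profiles, using the exponential representation of Herglotz functions as in \cite{Cr}.

\begin{lemma}\label{lemclass}
A limit profile with no eigenvalue in $(0,1)$ is identically $1$. A limit profile with an eigenvalue $\lambda_0\in(0,1)$ is a translate of $1+Q_{\lambda_0}$, and in that case $\lambda_0\ge\frac12$.
\end{lemma}

\begin{proof}
We drop the tildes. If there is no eigenvalue, put $\lambda_0=\frac14$. Let $s=\lambda_0^{-2}$, and let $G$ be as in Lemma \ref{lemdef}(c). For $e\in\R^2$, the Herglotz function $g=e^TGe$ is imaginary almost everywhere on $\Sigma$ by Lemma \ref{lemrefl}. It is real and meromorphic on $(-1,1)$, and by Lemma \ref{lemspeed} its only possible poles there are $\pm\lambda_0$. Unless $g\equiv0$, its boundary argument is therefore $\pi/2$ on $\Sigma$, and a step function with values $0$ and $\pi$ on $(-1,1)$. The formula
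\[
\log g(\lambda)=\text{const}+\frac1\pi\int_\R\Big(\frac1{\xi-\lambda}-\frac\xi{1+\xi^2}\Big)\arg g(\xi+i0)\,d\xi
\]
then shows that $\kappa g$ is rational, regular at $\pm1$, and $O(\lambda)$ at infinity. So $4\kappa(1-s\lambda^2)G$ is a real polynomial of degree at most three. At $\lambda=0$ we have $G_{12}=\frac12$. By \eqref{sym},
\[
4\kappa(1-s\lambda^2)G=\begin{pmatrix}\lambda(q_1+q_3\lambda^2)&1-s\rho\lambda^2\\1-s\rho\lambda^2&\lambda(p_1+p_3\lambda^2)\end{pmatrix}.
\]
The coefficients $q_1,q_3,p_1,p_3,\rho$ are continuous functions of $x$, and they are bounded by \eqref{weyl}. Letting $\lambda\to i\infty$ in Lemma \ref{lemdef}(c) gives $q_3\le0$.

By \eqref{phieq},
\begin{gather*}
dG_{11}=-G_{11}dx+\lambda G_{12}dm,\qquad dG_{22}=G_{22}dx-\lambda G_{12}dm,\\
dG_{12}=\tfrac\lambda2(G_{22}-G_{11})dm .
\end{gather*}
The terms of order $\lambda$ show that $q_1=q$ and $p_1=p$. The terms of higher order give
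\begin{equation}\label{coef1}
dq_3=-q_3\,dx-s\rho\,dm,\qquad s\,d\rho=-v\,dm,\qquad(p_3-q_3)\,dm=0 .
\end{equation}
The identity $\det G=-\frac14$ gives
\begin{equation}\label{coef2}
pq=1+2s(1-\rho),\qquad s^2\rho^2-qp_3-pq_3=s^2+2s,\qquad p_3q_3=s^2 .
\end{equation}
Hence $p_3=q_3=-s$ on the support of $m$. A gap in this support is bounded by \eqref{ell}, and $q_3$ would be strictly monotone on it with equal values at its ends. So $m$ has full support and $p_3=q_3=-s$ everywhere. Now \eqref{coef1} and \eqref{coef2} give
\[
\rho\,dm=dx,\qquad u=1+\tfrac s2(1-\rho^2),\qquad v^2=\tfrac{s^2}4(1-\rho)^2\big((1+\rho)^2-4\lambda_0^2\big).
\]
In particular $\rho\ge0$, and $\rho\to1$ as $|x|\to\infty$.

The primitive $y$ of $m$ is an increasing homeomorphism of $\R$. In this variable, $x_y=\rho$, $\rho_y=-v/s$ and $v_y=u\rho-1$, so $(\rho,v)$ solves a smooth autonomous system. Either $\rho\equiv1$, or $\rho$ has an extreme value different from $1$. There $v=0$, and so $\rho=2\lambda_0-1$. This forces $\lambda_0\ge\frac12$, and by uniqueness $\rho$ is a translate of the function $\rho_{\lambda_0}$ in \eqref{soliton}. If there is no eigenvalue, our choice $\lambda_0=\frac14$ leaves only $u\equiv1$. If $\lambda_0$ is an eigenvalue, then $u\not\equiv1$, since the constant state has none.
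\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Existence and uniqueness were proved in Lemma \ref{lemexist}, and the convergence of the eigenvalues in Lemma \ref{lemeig}.

\emph{Step 1: the positions.} Fix $\lambda_0\in\Lambda$. Let $\delta>0$ be smaller than the distance from $2/\lambda_0-2$ to $0$ and to the other numbers $2/\lambda-2$, $\lambda\in\Lambda$. Call $x$ a \emph{crest} at time $t$ if
\[
u(t,x)=\max_{[x-1,x+1]}u(t,\cdot),\qquad|u(t,x)-1-(2/\lambda_0-2)|\le\delta .
\]
By Lemma \ref{lemclass}, the only limit profile along a sequence of crests $(t_n,x_n)$ with $t_n\to\infty$ is $1+Q_{\lambda_0}$. By Lemma \ref{lemspeed}, $x_n/t_n\to c(\lambda_0)$. Conversely, if a limit profile along $(t_n,x_n)$ has the eigenvalue $\lambda_0$, then $x_n$ stays at bounded distance from a crest. At each time choose a maximal family of crests $z_1(t),\dots,z_{d(t)}(t)$ with mutual distances at least $1$. Their number is bounded by \eqref{bounds}. Their mutual distances tend to infinity, because $Q_{\lambda_0}$ has only one local maximum.

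\emph{Step 2: the count.} Let $\mathcal J=\{j:\lambda_j^\infty=\lambda_0\}$. We claim that $d(t)=\#\mathcal J$ for large $t$. Let $t_n\to\infty$ with $d(t_n)=d$. Along a subsequence, for $i\le d$ and $j\in\mathcal J$,
\[
\Psi_j(t_n,z_i(t_n)+\cdot)\to\gamma_{ij}\Psi_*\qquad\text{locally uniformly},
\]
where $\Psi_*$ is the normalized eigenfunction of $1+Q_{\lambda_0}$ and $\gamma_{ij}\in\R$. By \eqref{Dconv}, $\sum_j\gamma_{ij}^2=1$ for each $i$.

Let $O_n(L)$ be the set of points at distance greater than $L$ from all $z_i(t_n)$. By \eqref{Dconv} and the converse statement in Step 1,
\[
\lim_{L\to\infty}\limsup_{n\to\infty}\|\Psi_j(t_n)\|_{L^\infty(O_n(L))}=0 .
\]
By \eqref{conv} and the $L^2$ bound on $A-A_0$, the same holds with $L^2$ in place of $L^\infty$. We can thus pass to the limit in the normalizing integral \eqref{norming}, which gives $\sum_i\gamma_{ij}^2=1$ for each $j$. Summing in both orders gives $d=\#\mathcal J$. In particular $d\ge1$, and so $\lambda_0\ge\frac12$ by Lemma \ref{lemclass}.

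We label these crests $x_j(t)$, $j\in\mathcal J$, and do this for every $\lambda_0\in\Lambda$. Positions belonging to different points of $\Lambda$ separate because their speeds differ.

\emph{Step 3: the remainder.} Let $w_k$ be the function inside the norm in \eqref{resolution}. Put $\varepsilon_k=2/\lambda_{k+1}^\infty-2$, so that $\varepsilon_k\to0$ as $k\to N$. By Lemma \ref{lemclass} and Steps 1 and 2, every limit of $w_k(t_n,x_n+\cdot)$ in $H^1_{loc}$ is either $0$ or a translate of some $Q_{\lambda_j^\infty}$ with $j>k$. Such a limit and its derivative are bounded by $\varepsilon_k$. Hence
\[
\limsup_{t\to\infty}\|w_k(t)\|_{L^\infty}\le\varepsilon_k .
\]
Since the positions separate, weak convergence also gives $\limsup_{t\to\infty}\|w_k(t)\|_{H^1}\le M$.

For the derivative, recall that $v_x\le M+m^-$ and that limit profiles are $C^1$. Comparing $v(t,x)$ with its averages over short intervals on either side of $x$, we get, uniformly in $x$ as $t\to\infty$,
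\[
|\partial_xw_k(t,x)|\le\varepsilon_k+o(1)+m^-(t)([x-1,x+1]).
\]
If $m_0\ge0$, the last term vanishes, and \eqref{resolution} follows for $p=\infty$. In general, fix $\varepsilon>0$. The last term exceeds $\varepsilon$ only on a set covered by $C/\varepsilon$ unit intervals. On each of these we use the convergence in $H^1_{loc}$. It follows that the measure of the set $\{|\partial_xw_k(t)|>\varepsilon_k+2\varepsilon\}$ tends to zero. Since $\partial_xw_k$ is bounded, for $2<p<\infty$ we obtain
\[
\limsup_{t\to\infty}\|w_k(t)\|_{W^{1,p}}^p\le M^2(\varepsilon_k+2\varepsilon)^{p-2}.
\]
Letting $\varepsilon\to0$ and $k\to N$ gives \eqref{resolution}, and Theorem \ref{main} is proved.
\end{proof}

\end{document}
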